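\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pb}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathcal G}
\newcommand{\B}{\mathcal B}
\newcommand{\V}{\mathcal V}
\newcommand{\J}{\mathcal J}
\newcommand{\ep}{\varepsilon}

\title{Hydrodynamic large deviations for the exclusion process\\ with overtaking}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the exclusion process on $\Z$ with $n+1$ species in which a particle overtakes a slower neighbour at a rate equal to the difference of their speeds. Its Euler equations are a coupled hyperbolic system of $n$ conservation laws, of which the Leroux system is a special case. We prove a full sample path large deviation principle in the Euler scaling, with no added viscosity and no restriction on the size or regularity of the deviation. The rate function is finite only on weak solutions. On solutions of bounded variation with densities bounded below, it is the positive part of the entropy production. This extends the Jensen--Varadhan theory from one conservation law to a system.
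\end{abstract}

\section{Introduction}

The exclusion process with overtaking was introduced by Karimipour \cite{K} as a model of traffic. Each site of $\Z$ holds one particle, of a species $\alpha\in\{0,\dots,n\}$ with speed $a_\alpha$. A particle changes places with a slower right neighbour at a rate equal to the difference of their speeds. For $n=1$ this is the TASEP, and for $n=2$ it is a totally asymmetric case of the Arndt--Heinzel--Rittenberg model \cite{AHR}. Homogeneous product measures are invariant, and the Euler equations for the densities are
\begin{equation}\label{pde}
\partial_t\rho_\alpha+\partial_x\Big[\rho_\alpha\Big(a_\alpha-\sum_\beta a_\beta\rho_\beta\Big)\Big]=0,\qquad \alpha=0,\dots,n.
\end{equation}
With three equally spaced speeds, \eqref{pde} is the Leroux system. T\'oth and Valk\'o \cite{TV} derived systems of this kind up to the first shock. Fritz and T\'oth \cite{FT} went beyond shocks for the Leroux system by adding a stirring of diverging intensity, and obtained convergence to the set of entropy solutions. Riemann invariants and Riemann problems for these models are studied in \cite{CZ,SZ}.

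For the TASEP, Jensen \cite{J} and Varadhan \cite{V} found that the deviations with probability $e^{-O(N)}$ are the non-entropic weak solutions of the Burgers equation. They proposed the positive part of the entropy production as the cost. They proved the upper bound, and the lower bound for special solutions, a class enlarged in \cite{Vi}. Analogous results for scalar viscous conservation laws are in \cite{BBMN,M}. The full principle for the TASEP was proved by Quastel and Tsai \cite{QT} from determinantal formulas, with a relaxation of the Jensen--Varadhan functional as rate function. See also \cite{DDV} for the directed landscape. These works concern one conserved quantity. With several, large deviations are known in the diffusive scaling, for instance \cite{FSV}, but we know of no such theorem in the Euler scaling for a coupled system like \eqref{pde}.

Here we prove the full large deviation principle for the process with overtaking, for every $n$ and all distinct speeds. The process starts either from equilibrium or from an arbitrary profile with densities bounded below. We identify the rate function with the Jensen--Varadhan functional on solutions of bounded variation with densities bounded below. We also compute the rate function of the vector of integrated currents.

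The proof combines exponential tightness with a characterization of the limit points, which are now rate functions. No monotone coupling or formula for the transition probabilities is used. The upper bound comes from a comparison with a product of last passage problems. The lower bound comes from a family of submartingales, with which we steer the system through finitely many prescribed heights at optimal cost. The reduction to finitely many heights, each assigned to a point of the earlier profile, follows \cite{QT}. We import two facts on last passage percolation, from \cite{BEMSS,EJS}.

Some questions remain. We do not prove that the rate function equals the positive entropy production on every rough weak solution. We also do not treat partially asymmetric rates or open boundaries.

Section \ref{s:model} contains the model and the results, and Section \ref{s:heur} explains the form of the rate function. Section \ref{s:tight} gives exponential tightness and the upper bound. The limit points are characterized in Section \ref{s:char}. The microscopic estimates are proved in Section \ref{s:micro}, and Appendix \ref{s:app} relates the rate function to entropy production.

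\section{The exclusion process with overtaking}\label{s:model}

Fix $n\ge1$ and $a_0<\dots<a_n$, and put $\Lambda=a_n-a_0$. The process lives on $\{0,\dots,n\}^{\Z}$ and has generator
\[
\mathcal LF(\eta)=\sum_{x\in\Z}(a_{\eta(x)}-a_{\eta(x+1)})_+\,[F(\eta^{x,x+1})-F(\eta)],
\]
where $\eta^{x,x+1}$ is $\eta$ with the letters at $x$ and $x+1$ exchanged. We call $\{x,x+1\}$ the bond $x$, and construct the process from marked Poisson clocks of rate $\Lambda$ on the bonds.

The height $H(x,t)\in\Z^{n+1}$ is defined by $H(0,0)=0$, by $H(x,t)-H(x-1,t)=e_{\eta_t(x)}$, and by the rule that an exchange at bond $x$ changes only $H(x,\cdot)$. Thus $H(x,0)-H(x,t)$ is the vector of currents through bond $x$.

A \emph{profile} is a map $f:\R\to\R^{n+1}$ with nondecreasing components and $\sum_\alpha f_\alpha(x)=x$. It is \emph{regular} if all the $f_\alpha'$ are bounded below by a positive constant. A \emph{path} is a continuous $h:\R\times[0,\infty)\to\R^{n+1}$ such that each $h(\cdot,t)$ is a profile. Paths carry the locally uniform topology, and we write $p(x,t)=(h(x,t),t)\in\R^{n+2}$. We study the random path
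\[
h^N(x,t)=N^{-1}H(Nx,Nt),
\]
with $H$ interpolated linearly between integer sites and times. We omit integer parts. On compact sets, rounding and interpolation change $h^N$ by a fixed amount only with superexponentially small probability.

\subsection{Hydrodynamic equations}

Let $\Sigma$ be the simplex of probability vectors on $\{0,\dots,n\}$. For $\rho\in\Sigma$ put $u=\sum_\alpha a_\alpha\rho_\alpha$ and $\chi_\alpha(\rho)=\rho_\alpha(a_\alpha-u)$. The increments of constant solutions of \eqref{pde} form the closed cone
\[
\G=\{(x\rho-t\chi(\rho),t):\rho\in\Sigma,\ x\in\R,\ t\ge0\}.
\]

\begin{defin}
A path $h$ is a \emph{weak solution} if it is Lipschitz and $\partial_th+\chi(\partial_xh)=0$ a.e. It is \emph{admissible} if $p(x,t)-p(y,s)\in\G$ for all $x,y$ and all $s<t$.
\end{defin}

For $\Delta=(k,t)\in\R^{n+1}\times\R$ define the linear forms
\[
\phi_w(\Delta)=t+\sum_\alpha\frac{k_\alpha}{a_\alpha-w},\qquad \Phi_A(\Delta)=\int_A\phi_w(\Delta)\,dw,
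\]
and put $\ell_w(\rho)=\phi_w(\rho,0)$. Let $W_i=(a_{i-1},a_i)$ for $1\le i\le n$, $W_0=(-\infty,a_0)$ and $W_{n+1}=(a_n,\infty)$. We call $1,\dots,n$ the \emph{families}. We have $\partial_w\ell_w>0$ and
\begin{equation}\label{ell}
\ell_w(\rho)=\frac{\prod_{i=1}^n(w_i-w)}{\prod_\alpha(a_\alpha-w)},\qquad
\rho_\alpha=\frac{\prod_i(w_i-a_\alpha)}{\prod_{\beta\ne\alpha}(a_\beta-a_\alpha)},\qquad u=\sum_\alpha a_\alpha-\sum_iw_i .
\end{equation}
This is a bijection between $\rho\in\Sigma$ and $(w_i)\in\prod_{i=1}^n\overline W_i$. The $w_i$ are Riemann invariants of \eqref{pde}; compare \cite{SZ}. For $t>0$ and $r=u+x/t$, the vector $\Delta=(x\rho-t\chi(\rho),t)$ satisfies
\begin{equation}\label{rep}
k_\alpha=t\rho_\alpha(r-a_\alpha),\qquad \phi_w(\Delta)=t(r-w)\ell_w(\rho).
\end{equation}
Let $\lambda_0\le\dots\le\lambda_n$ be the numbers $r,w_1,\dots,w_n$ in increasing order. They are the roots of the polynomial $\phi_w(\Delta)\prod_\alpha(a_\alpha-w)$, so they depend continuously on $\Delta$.

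We say that $\Delta$ has \emph{type} $i\in\{0,\dots,n+1\}$ if $k_\alpha\ge0$ for $\alpha<i$ and $k_\alpha\le0$ for $\alpha\ge i$. Then $\phi_w(\Delta)$ is concave and at most $t$ on $W_i$. We call $\Delta$ \emph{$i$-proper} if, in addition, $\sup_{W_i}\phi_w(\Delta)\ge0$.

\begin{lem}\label{l:alg}
Let $\Delta=(k,t)$ with $t>0$, and write $\phi=\phi_w(\Delta)$, $x=\sum_\alpha k_\alpha$.
\begin{itemize}
\item[a)] $\Delta$ is $i$-proper if and only if \eqref{rep} holds with some $\rho\in\Sigma$ and $r\in\overline W_i$. So $\Delta\in\G$ if and only if it is proper for some $i$. This persists when $t$ is increased, and it holds if $\phi$ has a zero in each of $W_1,\dots,W_n$.
\item[b)] Let $\Delta\in\G$ and $1\le i\le n$. On $W_i$ we have $\phi<0<\phi'$ if $w<\lambda_{i-1}$, $\phi>0$ if $\lambda_{i-1}<w<\lambda_i$, and $\phi,\phi'<0$ if $w>\lambda_i$. At every real critical point, $\phi\ge0$.
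\item[c)] Let $\Delta\in\G$. If $k_i<0$ then $\lambda_i<a_i$, and if $k_{i-1}>0$ then $\lambda_{i-1}>a_{i-1}$. If $x\ge\Lambda t$ then $k\ge0$ and $\lambda_i\ge a_i$. If $x\le-\Lambda t$ then $k\le0$ and $\lambda_{i-1}\le a_{i-1}$. In all cases $|k|_1\le|x|+\Lambda t$.
\end{itemize}
\end{lem}

\begin{proof}
If \eqref{rep} holds with $r\in\overline W_i$, then $\Delta$ has type $i$ and $\lim_{w\to r}\phi\ge0$. If $\phi$ vanishes in each of $W_1,\dots,W_n$, its numerator has one more real root $r$, and \eqref{rep} holds. An $i$-proper vector is a limit of vectors of type $i$ with no zero entry and $\sup_{W_i}\phi>0$. These have such zeros, with $r\in W_i$. This proves a).

On $W_i$, $\ell_w$ has the sign of $w-w_i$. Moreover $\phi+(r-w)\phi'=t(r-w)^2\partial_w\ell_w\ge0$. These facts give b). Part c) is read off from \eqref{ell} and \eqref{rep}.
\end{proof}

In particular, admissible paths are uniformly Lipschitz.

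\subsection{Large deviations}

For each family define
\[
J_i(\Delta)=\int_{W_i}\big(\phi_w(\Delta)\big)_+\,dw .
\]
This function is subadditive and lower semicontinuous. It is finite exactly when $k_i\le0\le k_{i-1}$. For an admissible path and $s<t$ put
\begin{equation}\label{calJ}
\J(x;s,t)=\min\Big\{\sum_{i=1}^nJ_i\big(p(x,t)-p(y_i,s)\big):\ y_1\ge\dots\ge y_n,\ |y_i-x|\le3\Lambda(t-s)\Big\}.
\end{equation}
We have $\J\le\Lambda(t-s)$. Indeed, let $y_i$ be the least $y\ge x-\Lambda(t-s)$ for which the increment has $k_\alpha\le0$ for all $\alpha\ge i$. These points are ordered, and the $i$-th increment has type $i$.

\begin{defin}
For admissible $h$ let
\[
I_{s,t}(h)=\sup\sum_l\sum_{x\in X_l}\J(x;t_{l-1},t_l).
\]
The supremum is over finite partitions $(t_l)$ of $[s,t]$ and finite sets $X_l$ whose points are more than $6\Lambda(t_l-t_{l-1})$ apart. Put $I(h)=\sup_tI_{0,t}(h)$, and $I(h)=\infty$ if $h$ is not admissible.
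\end{defin}

Clearly $I_{s,t}\ge I_{s,v}+I_{v,t}$. We consider two initial conditions, each with an initial cost $S$.
\begin{itemize}
\item[(D)] The initial configurations are deterministic and $h^N(\cdot,0)$ converges to a regular profile $f^0$. Then $S(f^0)=0$ and $S=\infty$ elsewhere.
\item[(E)] The letters are independent with a common law $\bar\rho$ having positive entries. Then $S(f)=\int\sum_\alpha f_\alpha'\log(f_\alpha'/\bar\rho_\alpha)\,dx$ if $f(0)=0$, and $S(f)=\infty$ otherwise.
\end{itemize}

\begin{thm}\label{t:ldp}
Under {\rm(D)} or {\rm(E)}, the paths $h^N$ satisfy the large deviation principle with speed $N$ and good rate function $S(h(\cdot,0))+I(h)$.
\end{thm}

The thermodynamic entropy and its flux are $\mathfrak s(\rho)=\sum_\alpha\rho_\alpha\log\rho_\alpha$ and $\mathfrak q(\rho)=\sum_\alpha\chi_\alpha(\rho)\log\rho_\alpha-u$.

\begin{thm}\label{t:jv}
If $I(h)<\infty$, then $h$ is a weak solution. Let $h$ be a weak solution such that $\rho=\partial_xh$ has locally bounded variation in $\R\times(0,\infty)$ and components bounded away from zero. Then
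\[
I(h)=\big(\partial_t\mathfrak s(\rho)+\partial_x\mathfrak q(\rho)\big)^+\big(\R\times(0,\infty)\big).
\]
\end{thm}

\begin{cor}\label{c:cur}
Assume {\rm(D)} and fix $x$ and $t>0$. On the hyperplane $\sum_\alpha k_\alpha=x$, the rate function of $h^N(x,t)$ is
\[
\sum_{i=1}^n\min_{y\in\R}J_i\big(k-f^0(y),t\big)
\]
if $(k-f^0(y),t)\in\G$ for all $y$, and is infinite otherwise. It has exactly one zero. Hence $h^N$ converges exponentially fast in probability to a single weak solution.
\end{cor}

\section{Heuristics for the rate function}\label{s:heur}

We start with an exact computation. Let a weak solution jump from $\rho^-$ on the left to $\rho^+$ on the right along a line of speed $\xi$, both states having positive entries. The derivative $\dot p=(k,1)$ of $p$ along the line has the two representations \eqref{rep}, with $r^\pm=u^\pm+\xi$. Comparing roots, we find one family $i$ with $r^\mp=w_i^\pm$, and the other invariants do not jump. By \eqref{ell},
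\[
\xi\mathfrak s-\mathfrak q=\sum_\alpha k_\alpha\log\rho_\alpha+u=\sum_\alpha k_\alpha\log|a_\alpha-w_i|-w_i+\text{terms that do not jump}.
\]
The entropy produced per unit time is therefore
\begin{equation}\label{prod}
\mathfrak q(\rho^+)-\mathfrak q(\rho^-)-\xi\big(\mathfrak s(\rho^+)-\mathfrak s(\rho^-)\big)=\int_{w_i^-}^{w_i^+}\phi_w(\dot p)\,dw .
\end{equation}
It is negative if $w_i^->w_i^+$. If $w_i^-<w_i^+$ it equals $J_i(\dot p)$, and we call the jump an \emph{$i$-antishock}.

For $A=(w_i^-,w_i^+)$, the function $x\mapsto\Phi_A(p(x,t))$ is maximal on the antishock, and \eqref{prod} is the speed at which this maximum rises. Heuristically, $\exp(N\max_x\Phi_A)$ is a martingale up to polynomial factors. Raising the maximum by $\kappa$ should then have probability $e^{-N\kappa}$, and $I$ adds up these costs. Proposition \ref{p:main} is the rigorous form of this picture.

\section{Exponential tightness}\label{s:tight}

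\begin{prop}
The laws of $h^N$ are exponentially tight at speed $N$.
\end{prop}

\begin{proof}
A box of $\delta N$ bonds and duration $\delta N$ contains more than $2\Lambda\delta^2N^2$ rings with probability at most $e^{-c\delta^2N^2}$. Otherwise one of its bonds rings at most $2\Lambda\delta N$ times. As $H$ is Lipschitz in $x$, the oscillation of $h^N$ in the box is then $O(\delta)$. Cover each compact set by finitely many boxes and apply the Arzel\`a--Ascoli criterion.
\end{proof}

By \cite[Lemma 4.1.23]{DZ}, every subsequence has a further subsequence satisfying the large deviation principle with some good rate function. Fix such a limit point $I^*$. We have to show that $I^*=S+I$. The path restricted to $[0,t]$ has rate function
\[
I_t^*(h)=\min\{I^*(h'):h'=h\text{ up to time }t\}.
\]
This is nondecreasing in $t$ and lower semicontinuous in $(h,t)$. Also $I^*_0=S$, by Mogulskii's theorem in case (E).

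\begin{prop}\label{p:main}
{\rm a)} $I^*(h)=\infty$ unless $h$ is admissible. For admissible $h$, $I_t^*(h)\ge I_s^*(h)+I_{s,t}(h)$.

{\rm b)} Let $(A_b)$ be finitely many intervals in a compact set $K\subset\bigcup_{i=1}^nW_i$, and let $x_b\in\R$. If $I_t^*(h)<\infty$ and $\tau>0$, there are a path $h'$, equal to $h$ up to time $t$, and points $x_b'$ with $|x_b'-x_b|\le C\tau$, such that
\[
I^*(h')\le I_t^*(h)+\sum_b\Phi_{A_b}\big(p'(x_b',t+\tau)-p(x_b,t)\big).
\]
The constant $C$ depends only on $K$ and on the number of intervals.
\end{prop}

\begin{proof}
a) The first claim follows from Lemma \ref{l:fast}, since a bounded neighbourhood contains polynomially many microscopic values. For the second, use the Markov property at time $s$, Lemma \ref{l:upper}, the lower semicontinuity of $J_i$ and the bound $\J\le\Lambda(t-s)$. They give $I^*_t\ge I^*_s+\sum_{x\in X}\J(x;s,t)$ for every separated set $X$. Iterate along a partition.

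b) Let
\[
\Gamma(h')=\sum_b\max_{|x-x_b|\le C\tau}\Phi_{A_b}\big(p'(x,t+\tau)-p'(x_b,t)\big).
\]
By Lemma \ref{l:lower}, the conditional expectation of $e^{N(\Gamma(h^N)\wedge C\tau)}$ given the past at time $t$ is at least $e^{-o(N)}$. Let $F$ be the set of paths whose restriction to $[0,t]$ lies in a closed neighbourhood of that of $h$. The large deviation lower bound and the upper half of Varadhan's lemma give $-I_t^*(h)\le\sup_F(\Gamma\wedge C\tau-I^*)$. Shrink the neighbourhood and use the compactness of the level sets.
\end{proof}

Part a) gives $I^*\ge S+I$.

\section{Characterization of limit points}\label{s:char}

We now deduce $I^*\le S+I$ from Proposition \ref{p:main}. The arguments of this section are deterministic.

\subsection{Moving markers backwards}

Fix an admissible path with $I_{s,t}<\infty$. Consider finitely many \emph{markers} $e$, each with a family $i(e)$ and a position $y_e$. We say that $(y',v')$ \emph{precedes} $(y,v)$ if $v'\le v$, $|y_e'-y_e|\le3\Lambda(v-v')$, and $y_e'\ge y_{e'}'$ whenever $y_e\ge y_{e'}$ and $i(e)\le i(e')$. This relation is transitive, and closed in $(y',v')$. Under it, markers with the same family and position stay together.

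\begin{lem}\label{l:back}
Let $\Theta(y,v)$ be lower semicontinuous and fix $\bar y$. Suppose that for each $(y,v)$ preceding $(\bar y,t)$ with $v>s$, and all $(y',v-\tau)$ preceding $(y,v)$,
\[
\Theta(y',v-\tau)\le\Theta(y,v)+\sum J_{i(e)}\big(p(y_e,v)-p(y_e',v-\tau)\big)+o(\tau).
\]
Here the sum has one term for each occupied pair of family and position, and $o(\tau)$ may depend on $(y,v)$. Then some $(y,s)$ preceding $(\bar y,t)$ satisfies $\Theta(y,s)\le\Theta(\bar y,t)+I_{s,t}$.
\end{lem}

\begin{proof}
Consider the times $v\in[s,t]$ for which some $(y,v)$ precedes $(\bar y,t)$ and $\Theta(y,v)\le\Theta(\bar y,t)+I_{v,t}+\ep(t-v)$. By compactness there is a least one. Suppose it exceeds $s$. For small $\tau$, distinct positions are more than $6\Lambda\tau$ apart. Move each marker $e$ to the $i(e)$-th point of a minimizer for $\J(y_e;v-\tau,v)$, using one minimizer per position. The sum above is then at most $I_{v-\tau,v}$, so $v-\tau$ qualifies too. This contradiction shows that $s$ qualifies. Let $\ep\to0$.
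\end{proof}

\subsection{The cost of prescribed heights}

\emph{Pins} are points $q_1,\dots,q_m\in\R^{n+2}$ with a common time $T$, such that each $q_{l+1}-q_l$ is nonzero with nonnegative entries. A point $p$ with time less than $T$ is \emph{feasible} if $q_l-p\in\G$ for all $l$. Fix a feasible $p$ and a family $i$, and write
\[
c_l(w)=\phi_w(q_l-p),\qquad\lambda_l^-=\lambda_{i-1}(q_l-p),\qquad\lambda_l^+=\lambda_i(q_l-p).
\]
We use Lemma \ref{l:alg} b) throughout, together with
\begin{equation}\label{mono}
c_l'(w)<c_{l'}'(w)\qquad(l<l').
\end{equation}

Fix $w\in W_i$. By \eqref{mono} there is a \emph{cut} in $1,\dots,m$ which has exactly the indices with $c_l'(w)<0$ on its left. A \emph{run} at level $\vartheta$ is a maximal interval of indices on which $\phi_w(q_l)>\vartheta$. It is \emph{free} if $\vartheta<\phi_w(p)$ and it contains an index adjacent to the cut. Otherwise it is \emph{charged}. For $b\subset\{1,\dots,m\}$ define
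\[
B_w(b,p)=\int_\R\#\{\text{charged runs at level $\vartheta$ that meet }b\}\,d\vartheta .
\]
At most one run per level is free. It contains $j$ if and only if $\vartheta<\phi_w(p)+\psi_j$, where
\[
\psi_j=\min\Big\{\min_{l\ge j}c_l(w)\mathbf 1_{\{w>\lambda_l^+\}},\ \min_{l\le j}c_l(w)\mathbf 1_{\{w<\lambda_l^-\}}\Big\}\le0 .
\]
Hence, for nonempty $b$ and with a constant independent of $p$,
\begin{equation}\label{Bform}
B_w(b,p)=\mathrm{const}-\phi_w(p)-\max_{j\in b}\psi_j,\qquad B_w(\{j\},p)=c_j-\psi_j .
\end{equation}
Finally put $\hat\lambda_j^-=\max_{l\le j}\lambda_l^-$ and $\hat\lambda_j^+=\min_{l\ge j}\lambda_l^+$, both nondecreasing in $j$, and
\[
A(b)=\bigcup_{j\in b}(\hat\lambda_j^-,\hat\lambda_j^+).
\]

\begin{lem}\label{l:B}
\begin{itemize}
\item[a)] $B_w$ is monotone and subadditive in $b$, and $B_w(b,p)\ge(c_j)_+$ for $j\in b$. It does not decrease when more pins are inserted.
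\item[b)] For compact $K\subset W_i$ and feasible $p'\to p$,
\[
\int_K[B_w(b,p')-B_w(b,p)]\,dw=-\Phi_{A(b)\cap K}(p'-p)+o(|p'-p|).
\]
\item[c)] Let $j=\max b<j'=\min b'$ and $\hat\lambda_j^+\le\hat\lambda_{j'}^-$, with both numbers in $W_i$. Then $B_w(b\cup b',p)=B_w(b,p)+B_w(b',p)$ for a.e.\ $w$.
\item[d)] If $q_j-p$ has type $i$ for all $j\in b$, then $B_w(b,p)$ is bounded on $W_i$, uniformly for bounded $p$ and pins.
\end{itemize}
\end{lem}

\begin{proof}
a) This follows from the definition and \eqref{Bform}. New pins can only split runs and lower the $\psi_j$.

b) Let $w$ differ from all the $\lambda_l^\pm$. If $w\in A(b)$, then $\max_b\psi_j=0$ near $p$. Otherwise each $\phi_w(p)+\psi_j$, $j\in b$, is constant near $p$. By dominated convergence it remains to show that $\psi_j$ changes by $O(|p'-p|)$, uniformly on $K$. This is clear for a term whose indicator does not change. Suppose, say, that $\lambda_l^+(p)<w\le\lambda_l^+(p')=:w'$. Then $w'$ is close to $K$, and
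\[
0>\phi_w(q_l-p)\ge\phi_{w'}(q_l-p)=\phi_{w'}(p'-p).
\]
The other cases are symmetric.

c) Write $\hat\lambda_j^+=\lambda_l^+$ with $l\ge j$, and $\hat\lambda_{j'}^-=\lambda_{l'}^-$ with $l'\le j'$. At $\lambda_l^+$ we have $c_l'\le0\le c_{l'}'$, so $l\le l'$. A run meeting both sets therefore contains $l$ and $l'$. Let $w>\lambda_l^+$. If $e\ge l$ and $w>\lambda_e^+$, then $\lambda_e^+\ge\lambda_l^+$. So $c_e\ge c_l$ at $\lambda_e^+$, and hence at $w$. Thus $\psi_l=c_l$, and the run is free. For $w<\lambda_{l'}^-$ use $l'$ instead.

d) By a) and \eqref{Bform} we must bound $c_j$ and the relevant differences $c_j-c_l$ from above. The type condition bounds $c_j$. Let $l\ge j$, $w>\lambda_l^+$, and let $\bar w$ be the midpoint of $W_i$. If $w\ge\bar w$, then $(c_j-c_l)(w)\le(c_j-c_l)(\bar w)$. If $w<\bar w$, then $c_l(w)\ge c_l(\bar w)$. The case $l\le j$ is symmetric.
\end{proof}

An \emph{assignment} $y=(y_{ij})$ places one marker for each family $i$ and pin $j$. It is \emph{ordered} if it is nonincreasing in $i$ and nondecreasing in $j$. Its \emph{blocks} are the nonempty sets $\{j:y_{ij}=x\}$. For $K=\bigcup_iK_i$ with compact $K_i\subset W_i$, put
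\[
\B^K(y,t)=\sum_i\sum_x\int_{K_i}B_w\big(\{j:y_{ij}=x\},p(x,t)\big)\,dw,\qquad\V^K(t)=\inf_y\B^K(y,t).
\]
We write $\B$ and $\V$ when $K_i=W_i$. By Lemma \ref{l:B} a), b), $\B^K$ is lower semicontinuous and satisfies the hypothesis of Lemma \ref{l:back}. So if all points of an admissible path with times in $[s,t]$ are feasible, then
\begin{equation}\label{dp}
\V^K(s)\le\V^K(t)+I_{s,t}.
\end{equation}

\begin{lem}\label{l:pins}
Let $h$ be admissible with $I_{s,T}(h)<\infty$, and let $q_j=p(x_j,T)$ with $x_1<\dots<x_m$. Then there is an ordered assignment with $\B(y,s)\le I_{s,T}(h)$.
\end{lem}

\begin{proof}
Apply Lemma \ref{l:back} to $\B^K$, starting from $\bar y_{ij}=x_j$ at a time $t$ close to $T$. By Lemma \ref{l:alg} c), the pins $l\ne j$ do not enter $\psi_j$ there. So $B_w(\{j\},p(x_j,t))=(c_j)_+$, and $\B^K(\bar y,t)\to0$ as $t\uparrow T$. Let $t\uparrow T$ and then $K_i\uparrow W_i$, using compactness and lower semicontinuity.
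\end{proof}

\subsection{Steering from a regular profile}

\begin{prop}\label{p:steer}
Let $I_s^*(h)<\infty$ and let $f=h(\cdot,s)$ be regular. Take pins at time $T>s$ for which every $p(x,s)$ is feasible and $\V:=\V(s)<\infty$. Suppose that the points $z_{\alpha j}$ defined by $f_\alpha(z_{\alpha j})=(q_j)_\alpha$ are all distinct. Then there is a path $h'$, equal to $h$ up to time $s$, which passes through the pins, is regular at time $T$, and satisfies $I^*(h')\le I_s^*(h)+\V$.
\end{prop}

\begin{proof}
\emph{Step 1: a compact range of $w$ suffices.} Let $K_i^\delta=[a_{i-1}+\delta,a_i-\delta]$. There is $\delta_0>0$ such that $\phi_w(p(x,s))$ and $\phi_w(q_l)$ are strictly increasing in $x$ and $l$ for $w\in[a_i-\delta_0,a_i)$, and strictly decreasing for $w\in(a_{i-1},a_{i-1}+\delta_0]$. At every $p(x,s)$,
\begin{equation}\label{inner}
\lambda_l^-\le a_i-\delta_0,\qquad\lambda_l^+\ge a_{i-1}+\delta_0 .
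\end{equation}
Indeed, if $\lambda_l^->w=a_i-\delta_0$ at $x$, then $c_l(w)<0$ at $x$ and everywhere to its right. But $\lambda_l^-\le a_{i-1}$ far to the right, so $\lambda_l^-=w$ somewhere, a contradiction. The second bound is symmetric.

For $\delta<\delta_0$, the bound $B_w\ge(c_j)_+$ shows that $\B^{K^\delta}\to\infty$ as $|y|\to\infty$. So minimizers exist. The same holds, uniformly, at times up to $T$ along any admissible continuation.

We claim that for small $\delta$ every block of a minimizer at time $s$ has all its $\hat\lambda_j^\pm$ in $K_i^\delta$. Suppose instead that along a sequence $\delta\to0$ a fixed block $b$, at positions tending to $x$, contains $j$ with $\hat\lambda_j^+>a_i-\delta$. The minima are at most $\V$, so Fatou's lemma gives $J_i(q_l-p(x,s))<\infty$ for $l\in b$. This means $z_{il}\le x\le z_{i-1,l}$. Lemma \ref{l:alg} c) forces $x=z_{ij}$, hence $x<z_{i-1,l}$ for all $l\in b$. By the same lemma $A(b)$ stays away from $a_{i-1}$, and by \eqref{inner} it contains $(a_i-\delta_0,a_i-\delta)$. Since $f$ is regular,
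\[
\int_{A(b)\cap K_i^\delta}\ell_w(f')\,dw\ge c\log(1/\delta)-C>0 .
\]
Moving $b$ to the right then lowers the cost, by Lemma \ref{l:B} b). This contradiction and its mirror image prove the claim.

For $w>a_i-\delta$ the claim and the monotonicity of $c_l(w)$ in $l$ give $\psi_j=c_j$, so $B_w=0$. The same holds for $w<a_{i-1}+\delta$. Fix such a $\delta$ and put $K=K^\delta$, $K'=K^{\delta/2}$. Then $\V^K(s)=\V^{K'}(s)=\V$.

\emph{Step 2: the continuation scheme.} Fix a small $\ep>0$, and delay the pins to $q_l^t=q_l+(0,\ep(t-s))$. Let $C_1=m\Lambda+1$. Call $t\in[s,T-\sqrt\ep]$ \emph{reached} if some continuation of $h$ from time $s$, with finite $I^*$, satisfies the following for the pins $q^t$:
\begin{itemize}
\item[(i)] every point with time in $[s,t]$ is feasible and has $\max_{K_i}c_l\ge0$ for all $i,l$;
\item[(ii)] $I_t^*-I_s^*+\V^{K'}(t)\le\V+C_1\ep(t-s)$.
\end{itemize}
The time $s$ is reached, by Step 1. The reached times form a closed set, by compactness and lower semicontinuity. We show that if $t<T-\sqrt\ep$ is reached, then so is $t+\tau$ for all small $\tau$. We keep the name $h$ for the continuation.

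\emph{Step 3: the optimal blocks at a reached time.} Let $y$ minimize $\B^{K'}(\cdot,t)$. Delaying the pins does not lower $\V^K(s)$, by Lemma \ref{l:B} b). So \eqref{dp}, Proposition \ref{p:main} a) and (ii) give
\[
\B^{K'}(y,t)-\B^K(y,t)\le C_1\ep T .
\]
Suppose that $\hat\lambda_j^+\ge a_i-\delta/2$ at $y_{ij}$. By (i), $c_j\ge0$ on $[a_i-\delta,a_i-\delta/2]$. The integral of $|\phi_w(\Delta)|$ over this interval is a norm in $\Delta$, so the left side above is at least $c\sqrt\ep$. For small $\ep$ this is impossible. By symmetry and (i), all the $\hat\lambda_j^\pm$ at $y_{ij}$ lie in $K_i'$.

Next, $q_j^t-p(y_{ij},t)$ has $k_i<0<k_{i-1}$. To see this, take $l\ge j$ with $\lambda_l^+\in W_i$, so that $r,w_i<a_i$ in \eqref{rep} for the pin $l$. If $\rho_i=0$, then $i<n$ and $w_{i+1}=a_i$. Then $c_l<0$ on $W_{i+1}$, contrary to (i). So $k_i<0$ for the pin $l$, and hence for $j$. The other inequality is symmetric.

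These strict inequalities persist for a short time on any admissible continuation. During that time, for every point, pin and family, we have $k_i<0$ or $k_{i-1}>0$, by monotonicity in $x$. So $c_j\to-\infty$ at an end of each $W_i$. By Lemma \ref{l:alg} a), feasibility then follows from the inequalities $\max_{K_i}c_j\ge0$.

Split each block between all consecutive members $j<j'$ with $\hat\lambda_j^+\le\hat\lambda_{j'}^-$. By Lemma \ref{l:B} c) this costs nothing. Each resulting piece $b$ has a position $x_b$ and a single, possibly empty, interval $A_b=A(b)$. The intervals at one position are disjoint. Moving one piece cannot lower the cost, so
\begin{equation}\label{locmax}
\Phi_{A_b}\big(p(x,t)-p(x_b,t)\big)\le o(|x-x_b|).
\end{equation}

When a position carries several nonempty intervals of one family, we shorten them. Remove a length $\gamma$ at the two outermost ends and a length $\gamma^2$ at all other ends. On $K'$ the derivative $\partial_w\ell_w(\rho)$ lies between two positive constants. So for small $\gamma$ and all $\rho\in\Sigma$, the mean of $\ell_w(\rho)$ over a shortened interval lies between its means over the original lowest and highest intervals. Increments of a profile are multiples of elements of $\Sigma$, so \eqref{locmax} is preserved. We obtain open intervals $A_b'\subset A_b$ with $|A_b\setminus A_b'|\le2\gamma$, which satisfy \eqref{locmax} and have disjoint closures at each position.

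\emph{Step 4: one step forward.} Proposition \ref{p:main} b) gives continuations $h^\tau$ from time $t$ and points $x_b^\tau=x_b+O(\tau)$ with
\begin{equation}\label{kappa}
I_{t,t+\tau}(h^\tau)\le\kappa_\tau:=I^*(h^\tau)-I_t^*(h)\le\sum_b\Phi_{A_b'}\big(p^\tau(x_b^\tau,t+\tau)-p(x_b,t)\big).
\end{equation}
Fix $i,l$ and let $D(p)=\max_{w\in K_i}\phi_w(q_l^t-p)$. To prove (i) at $t+\tau$, we show that $D\ge-\ep\tau$ on $h^\tau$ during $[t,t+\tau]$.

Suppose that this fails at points $(x_\tau,v_\tau)$ along a sequence $\tau\to0$. As $D>0$ for large $|x|$, we may assume $x_\tau\to x^*$. Then $D(p(x^*,t))=0$. This maximum is attained at a single $w^*$, which is either a double zero $\lambda_l^-=\lambda_l^+$ or an endpoint of $K_i$.

At $p(x^*,t)$, no interval $(\hat\lambda_j^-,\hat\lambda_j^+)$ contains $w^*$. For a double zero this is immediate. If $w^*=\lambda_l^-=a_i-\delta$, then $\hat\lambda_j^-\ge w^*$ for $j\ge l$, and $c_j(w^*)<c_l(w^*)=0$ for $j<l$. The other endpoint is symmetric. Hence there are arbitrarily short open intervals $A^*$, with endpoint $w^*$, that avoid all the $A_b'$ located at $x^*$.

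Apply Lemma \ref{l:back} to $\Theta=-\sum_b\Phi_{A_b'}(p^\tau(y_b,v))$ on $[v_\tau,t+\tau]$, starting from the points $x_b^\tau$. Then apply it on $[t,v_\tau]$ with one more marker, starting at $x_\tau$ and carrying $A^*$. Its hypothesis holds because markers that can meet carry disjoint intervals. We obtain $y_b=x_b+O(\tau)$ and $y^*=x_\tau+O(\tau)$ such that
\[
\sum_b\Phi_{A_b'}\big(p^\tau(x_b^\tau,t+\tau)-p(y_b,t)\big)+\Phi_{A^*}(\Delta)\le\kappa_\tau,\qquad\Delta=p^\tau(x_\tau,v_\tau)-p(y^*,t).
\]
With \eqref{kappa} and \eqref{locmax} this gives $\Phi_{A^*}(\Delta)\le o(\tau)$. Also $|\Delta|\le C\tau$, with $C$ independent of $A^*$. Let $w_\tau$ attain $D(p(y^*,t))$, which is nonnegative by (i). Then $w_\tau\to w^*$, and
\[
D(p^\tau(x_\tau,v_\tau))\ge-\phi_{w_\tau}(\Delta)\ge-C|A^*|\tau-o(\tau).
\]
For short $A^*$ this is a contradiction, so (i) holds.

For (ii), place the piece $b$ at $x_b^\tau$. Since $\sum_b|A_b|\le m\Lambda$, Lemma \ref{l:B} a), b) and \eqref{kappa} give
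\[
\V^{K'}(t+\tau)\le\V^{K'}(t)-\kappa_\tau+m\Lambda\ep\tau+C\gamma\tau+o(\tau),
\]
with $C$ independent of $\gamma$. Choosing $C\gamma<\ep$ gives (ii). Therefore $T-\sqrt\ep$ is reached.

\emph{Step 5: conclusion.} Extend the path beyond $T-\sqrt\ep$ at no cost, and let $\ep\to0$. A limit $h'$ satisfies $I^*(h')\le I_s^*(h)+\V$. It passes through the pins, by feasibility and Lemma \ref{l:alg} c).

To prove regularity, add any two points of $h'$ at time $T$ to the pins, and call their indices $j<j'$. Lemma \ref{l:pins} gives an assignment for the enlarged set with $\B(y,s)\le\V$. By Lemma \ref{l:B} a), $\B^K(y,s)\ge\V$. So all its $B_w$ vanish a.e.\ outside $K$. The bounds \eqref{inner} hold for the new pins too. For $w\in(a_i-\delta,a_i)$ they give $\psi_j\le c_{j'}$, hence $B_w\ge c_j-c_{j'}$. Thus $\phi_w(p'(x,T))$ is nondecreasing in $x$ for these $w$, which means that $w_i\le a_i-\delta$ a.e. Likewise $w_i\ge a_{i-1}+\delta$. By \eqref{ell}, $h'(\cdot,T)$ is regular.
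\end{proof}

\subsection{Profiles with missing species}

A path of finite cost may lose a species on a whole interval. The next lemma removes this obstacle.

\begin{lem}\label{l:approx}
Let $f$ be a profile whose components map onto $\R$, and write $p(x)=(f(x),s)$. Suppose that every $p(x)$ is feasible for the pins $q$, and let $y$ be an ordered assignment with $\B(y,s)<\infty$. Let $f^\nu\to f$ be regular profiles at times $s^\nu\to s$. Then, for large $\nu$, there are pins $q^\nu\to q$ that satisfy the hypotheses of Proposition \ref{p:steer} for $f^\nu$, with $\limsup_\nu\V^\nu\le\B(y,s)$.
\end{lem}

\begin{proof}
By concavity, the indices for which $\Delta\in\G$ is proper form an interval $[L(\Delta),R(\Delta)]$. If $\Delta,\Delta'\in\G$ have the same time and $k\ge k'$, then
\begin{equation}\label{LR}
L(\Delta')\le R(\Delta).
\end{equation}
Otherwise both vectors have every type from $i=R(\Delta)$ to $i'=L(\Delta')>i$. Take $r\in\overline W_i$ and $r'\in\overline W_{i'}$ as in \eqref{rep}. Then $\phi_r(\Delta')<0\le\phi_r(\Delta)$ and $\phi_{r'}(\Delta)<0\le\phi_{r'}(\Delta')$, with values at endpoints read as limits. This is impossible, as $\phi_w(\Delta-\Delta')$ is nondecreasing on $[r,r']$.

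For $0\le\alpha\le n$ define the finite numbers
\begin{align*}
\zeta_{\alpha j}^-&=\sup\{x:L(q_l-p(x))>\alpha\text{ for some }l\le j\},\\
\zeta_{\alpha j}^+&=\inf\{x:R(q_l-p(x))\le\alpha\text{ for some }l\ge j\}.
\end{align*}
They are nonincreasing in $\alpha$ and nondecreasing in $j$, and $\zeta^-_{\alpha j}\le\zeta^+_{\alpha j}$ by \eqref{LR}. Since properness is a closed condition, $q_j-p(x)$ is $i$-proper on $[\zeta_{ij}^-,\zeta_{i-1,j}^+]$. Let $\tilde y_{ij}$ be the point of this interval nearest to $y_{ij}$. Then $\tilde y$ is ordered.

We claim that $\B(\tilde y,s)\le\B(y,s)$. Note first that $q_j-p(y_{ij})$ has type $i$, because $y$ is ordered and all the $J_i$ are finite. Take a block $b$ of family $i$ at $x_0$, and a part of it that moves to $\zeta>x_0$. Let $l$ be the first index with $\zeta_{il}^-=\zeta$. The members of this part are at least $l$, and the members of $b$ placed to the left of $\zeta$ are less than $l$.

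There are points $x\in(x_0,\zeta]$ arbitrarily near $\zeta$ with $L(q_l-p(x))>i$. At them $q_l-p(x)$ has type $i$ but is not $i$-proper, and $r\ge a_i$. So $\lambda_l^-\ge a_i$ there, and by continuity at $\zeta$. Thus $c_l<0<c_l'$ on $W_i$ at $\zeta$. For $l'<l$ we have $L(q_{l'}-p(\zeta))\le i$, so this vector has a representation with $r\le a_i$. If $w<\lambda_{l'}^-$, then $w<r$ and $c_{l'}(r)\ge0\ge c_l(r)$, so $c_{l'}(w)\ge c_l(w)$. Hence $\psi_l=c_l$, and every run containing $l$ is free at $\zeta$.

A run that meets this part and is charged at $\zeta$ therefore lies entirely to the right of $l$. It misses the members of $b$ placed to the left of $\zeta$. It is also charged at $x_0$, because $c_l'>0$ there. The mirror statement holds for parts that move left. So each run is counted by at most one part of $b$, and only if $b$ counted it. This proves the claim.

Put $z_{\alpha j}=\max(\zeta_{\alpha j}^-,\tilde y_{\alpha+1,j})$ for $\alpha<n$, and $z_{nj}=\zeta_{nj}^-$. These points are nondecreasing in $j$, lie in $[\zeta_{\alpha j}^-,\zeta_{\alpha j}^+]$, and satisfy $z_{ij}\le\tilde y_{ij}\le z_{i-1,j}$. The vector $q_j-p(z_{\alpha j})$ has types $\alpha$ and $\alpha+1$, so $f_\alpha(z_{\alpha j})=(q_j)_\alpha$. Define
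\[
z_{\alpha j}^\nu=z_{\alpha j}-\frac{2\alpha}\nu+\frac j{\nu^2},\qquad y_{ij}^\nu=\tilde y_{ij}-\frac{2i-1}\nu,\qquad(q_j^\nu)_\alpha=f_\alpha^\nu(z_{\alpha j}^\nu).
\]
For large $\nu$ the $z^\nu_{\alpha j}$ are distinct and interlace with the $y^\nu_{ij}$. On $[z_{ij}^\nu,z_{i-1,j}^\nu]$ the increment to the new pin has type $i$, and it is uniformly close to a compact set of $i$-proper vectors. Outside these intervals it has type $0$ or $n+1$. Since $\sup_{W_i}\phi_w$ is lower semicontinuous, a suitable pin time $T^\nu\to T$ makes all points feasible. Finally, the cost of $y^\nu$ converges to $\B(\tilde y,s)$ by \eqref{Bform}, Lemma \ref{l:B} d) and bounded convergence.
\end{proof}

\subsection{Proofs of Theorem \ref{t:ldp} and Corollary \ref{c:cur}}

\begin{proof}[Proof of Theorem \ref{t:ldp}]
Let $S(h(\cdot,0))+I(h)<\infty$. The components of $h(\cdot,t)$ map onto $\R$ at $t=0$, hence at all times. Fix $\delta>0$. We claim that for every $l\ge0$ there are paths $h^\nu$, regular at some times $t^\nu\to l\delta$, which converge to $h$ at the times $0,\delta,\dots,l\delta$ and satisfy
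\[
\limsup_\nu I^*(h^\nu)\le S(h(\cdot,0))+I_{0,l\delta}(h).
\]
For $l=0$ start from $f^0$ in case (D). In case (E) start from $(1-1/\nu)h(x,0)+x\bar\rho/\nu$ and use the convexity of $S$.

To pass from $l$ to $l+1$, take any finite set of pins on $h$ at time $(l+1)\delta$. Apply Lemma \ref{l:pins}, Lemma \ref{l:approx} and Proposition \ref{p:steer}, in this order. Then let the pins become dense along a diagonal sequence. As admissible paths are uniformly Lipschitz, this proves the claim.

Let $\delta\to0$ and $l\delta\to\infty$. Lower semicontinuity gives $I^*(h)\le S(h(\cdot,0))+I(h)$. So every limit point equals $S+I$, and the whole sequence satisfies the principle.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:cur}]
For one pin $B_w=(c_1)_+$, so $\V$ is the stated sum. Assignments of finite cost are ordered, since $f^0$ is regular. The contraction principle and Lemma \ref{l:pins} bound the rate from below. Lemma \ref{l:approx} with $f^\nu=f^0$, Proposition \ref{p:steer} and lower semicontinuity bound it from above.

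Let $k,k'$ be two zeros. For each $i$ there is $y$ with $\phi_w(k-f^0(y),t)\le0$ on $W_i$. By \eqref{inner}, whose proof used only feasibility and regularity, $\phi_w(k'-f^0(y),t)\ge0$ somewhere in $W_i$. Exchanging $k$ and $k'$, we see that $\phi_w(k'-k,0)$ vanishes in each $W_i$. Its numerator has degree at most $n-1$, so $k=k'$. Hence $S+I$ has a single zero, which is a weak solution by Theorem \ref{t:jv}.
\end{proof}

\section{Microscopic estimates}\label{s:micro}

\subsection{Last passage percolation}

Consider a finite word $\omega$ whose letters are declared \emph{fast} or \emph{slow}, every fast speed exceeding every slow one. A \emph{peak} is a fast letter followed by a slow one. Let only the peaks be exchanged, each at the difference of its two speeds. Let $F(\omega,t)$ be the probability that a peak remains at time $t$.

The sorting time is the last passage time of the Young diagram of inversions. Columns are fast letters, rows are slow letters, and the weights are independent exponentials with the differences of speeds as rates. Exchanging a peak removes a corner box, so it does not increase $F$. We use two published results on this model.
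\begin{itemize}
\item[(P1)] \cite{BEMSS} Exchanging the parameters of two adjacent columns preserves the joint law of the passage times of all rectangles that contain both columns or neither. The same holds for rows. Hence $F$ is unchanged when two adjacent fast letters, or two adjacent slow letters, are exchanged.
\item[(P2)] \cite{EJS} For a rectangle with $|k_\alpha|$ letters of species $\alpha$, the passage time is $\inf_w\sum_\alpha|k_\alpha|/|a_\alpha-w|+o(|k|)$ in probability. The infimum is over $w$ between the slow and the fast speeds present.
\end{itemize}

\begin{lem}\label{l:fast}
Let $(k,t)\notin\G$ with $t>0$, and let $k^N/N\to k$. Then, uniformly in $x,y$ and the initial configuration, $N^{-1}\log\Pb(H(x,Nt)-H(y,0)=k^N)\to-\infty$.
\end{lem}

\begin{proof}
Particles of one species keep their order. If $k_\alpha^N<0$, then $|k^N_\alpha|$ specified particles of species $\alpha$ start to the left of bond $y$ and end to the right of bond $x$. If $k_\beta^N>0$, then $k^N_\beta$ particles of species $\beta$ do the opposite. The former must all overtake the latter, which is impossible unless $k$ has a type. By Lemma \ref{l:alg} a), $k$ then has entries of both signs, and the infimum in (P2) exceeds $t$.

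Let $\omega_s$ be the word formed at time $s$ by these particles, for the species with $k_\alpha\neq0$. Each of its peaks is exchanged at its nominal rate or at rate zero. By (P1), $F(\omega_s,Nt-s)$ is a submartingale. So our probability is at most $1-F(\omega_0,Nt)$, and $\omega_0$ is a rectangle.

By (P2) we can fix $M$ and $t'>t$ so that a block with $\lfloor M|k_\alpha|\rfloor$ letters of each species has mean passage time at least $Mt'$. By (P1) we may arrange the rectangle so that it contains a square array of such blocks, of side $(1-o(1))N/M$. The sum of the block times along a diagonal near the main one is at most $Nt$ with probability at most $e^{-cN}$. These sums are independent, and each is a lower bound for the passage time. Using $d$ diagonals gives the bound $e^{-cdN}$, for every fixed $d$.
\end{proof}

\subsection{An auxiliary random walk}

Let $A=(w,w+\theta)$ have its closure strictly between the slow and the fast speeds. To a height function $H$ on an interval $[x_-,x_+]$ attach the walk
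\[
Y(x_-)=\theta^{-1}\Phi_A(H(x_-),0),\qquad Y(x)-Y(x-1)=\frac{\mathsf e_x}{a_{\eta(x)}-w},
\]
where the $\mathsf e_x$ are independent standard exponentials, with expectation $\mathbf E$. Walks of this kind are familiar from the matrix product ansatz \cite{DEHP,K}. A direct computation gives $\mathbf Ee^{\theta Y(x)}=e^{\Phi_A(H(x),0)}$. An exchange at an interior bond $x$ can be realized by swapping two increments, which changes only $Y(x)$.

Suppose that bond $x$ is a peak with rate $c$. Given the other values, $Y(x)$ has density proportional to $e^{-cy}$ above $Y(x-1)\vee Y(x+1)$. So if $Y^*$ is a function of the other values with $Y^*\ge Y(x\pm1)$, then
\begin{equation}\label{peak}
c\,\mathbf E\big(e^{\theta Y(x)}-e^{\theta Y^*}\big)_+=\theta\,\mathbf E\big[e^{\theta Y(x)};\,Y(x)>Y^*\big].
\end{equation}

As a first use we recover a known tail bound; compare \cite{R,EJ}. Let $U=\mathbf E\exp(\theta\max_{\rm peaks}Y)$, with $U=0$ for a sorted word. Exchanging the peak $x$ can create peaks only at $x\pm1$. Apply \eqref{peak} with $Y^*$ the maximum over these two bonds and the other peaks, and sum over $x$. This shows that $e^{\theta t}U$ is a supermartingale. Take a rectangle with $-k_\alpha$ letters of each fast species and $k_\alpha$ of each slow one. Until it is sorted, $U$ is at least $e^{\Phi_A(k,0)}$ times its initial value. Hence
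\begin{equation}\label{tail}
F(\omega,t)\le e^{-\Phi_A(k,t)} .
\end{equation}

\begin{lem}\label{l:lower}
Let $A_b$ be as in Proposition \ref{p:main} b), and let $x_b\in\Z$. There is $C$, depending only on $K$ and the number of intervals, such that for every initial configuration and $t\ge1$,
\[
\E\exp\Big\{Ct\wedge\sum_b\max_{|x-x_b|\le Ct}\Phi_{A_b}\big(H(x,t)-H(x_b,0),t\big)\Big\}\ge(Ct)^{-C}.
\]
\end{lem}

\begin{proof}
Start with $Z_b=\{x_b\}$. Whenever the clock of a bond $x\in Z_b$ rings, add $x\pm1$ to $Z_b$. Let $U_b=\mathbf E\exp(\theta_b\max_{Z_b}Y)$ for the walk attached to $A_b$. Starting the walk further to the left does not change this quantity, so enlarging $Z_b$ can only increase it. Exchanges outside $Z_b$ do not affect it.

After an exchange at $x\in Z_b$, the new maximum is at least the maximum $Y^*$ over $(Z_b\cup\{x\pm1\})\setminus\{x\}$. So $U_b$ loses at most $\mathbf E(e^{\theta_bY(x)}-e^{\theta_bY^*})_+$, which is zero unless $x$ is a peak. The events $\{Y(x)>Y^*\}$ are disjoint for different $x$. By \eqref{peak}, the losses weighted by their rates sum to at most $\theta_bU_b$.

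The relative loss of a product is at most the sum of the relative losses of its factors. Therefore $\prod_be^{\theta_bt}U_b$ is a submartingale. (The same mechanism underlies Harris' inequality \cite{H}.) It follows that
\[
\E\prod_b\sum_{x\in Z_b(t)}\exp\Phi_{A_b}\big(H(x,t)-H(x_b,0),t\big)\ge1 .
\]
Let $\Pi$ count the moves of the endpoints of the $Z_b$ and the rings at the $x_b$. It is a sum of finitely many Poisson variables of mean $\Lambda t$. The product above is at most $e^{C_0(t+\Pi)}$, which justifies the integrability. By H\"older's inequality, the event $\{\Pi>C't\}$ contributes at most $1/2$ when $C'$ is large. On its complement we obtain the claim.
\end{proof}

\subsection{The upper bound for prescribed heights}

\begin{lem}\label{l:upper}
Let $t\ge1$, let the sites $x_l$ be more than $6\Lambda t+2$ apart, and let $k^l\in\Z^{n+1}$. Put $M_l=2+t+|k^l-H(x_l,0)|$. Let $\J_l$ be the minimum of $\sum_iJ_i(k^l-H(y_i,0),t)$ over $y_1\ge\dots\ge y_n$ within $3\Lambda t$ of $x_l$. Then, for every initial configuration,
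\[
\Pb\big(H(x_l,t)=k^l\text{ for all }l\big)\le\prod_l\big(M_l^Ce^{-\J_l}+Ce^{-\Lambda t}\big).
\]
\end{lem}

\begin{proof}
\emph{Localization.} For each $l$ keep the letters and clocks within $3\Lambda t$ of $x_l$. Outside, use fresh clocks, the letter $n$ on the left and the letter $0$ on the right. These padded processes are independent. A discrepancy reaches $x_l$ only along a sequence of rings inside the interval, which has probability at most $Ce^{-\Lambda t}$. So it suffices to bound the probability for one padded process by $M^Ce^{-\J}$. We may drop the restriction on $|y_i-x_l|$, because moving $y_i$ from the padding to the end of the interval lowers $\phi_w$ for all $w\in(a_0,a_n)$. Translate so that $H(x_l,0)=0$.

\emph{Chains.} A chain of length $d$ consists of species $0=\beta_0<\dots<\beta_d=n$ and points $k^1,\dots,k^d\in\Z^{n+1}$ with $k^g_{\beta_g}>k^{g+1}_{\beta_g}$. Write $k(i)=k^g$ for $\beta_{g-1}<i\le\beta_g$. We prove by downward induction on $d$ that, for $t\le M$ and points of size $O(M)$,
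\begin{equation}\label{chain}
\Pb\big(\text{all $k^g$ are values of }H(\cdot,t)\big)\le M^C\exp\Big(-\min_{y_1\ge\dots\ge y_n}\sum_iJ_i\big(k(i)-H(y_i,0),t\big)\Big).
\end{equation}
The case $d=1$ is the lemma.

For the index $g$, call the species $\alpha\ge\beta_g$ fast, the species $\alpha\le\beta_{g-1}$ slow, and the others neutral. At time $s$, let $Z_g$ be the set of $x$ for which $k^g-H(x,s)$ is $\le0$ on fast, $\ge0$ on slow and $0$ on neutral species. It is an interval, on which $|H|=O(M)$ because of the padding. The chain condition puts $Z_{g+1}$ strictly to the left of $Z_g$.

If $Z_g=[x_-,x_+]$, then $\eta(x_-)$ is not slow and $\eta(x_++1)$ is not fast. Form a word $\omega_g$ by writing, in this order:
\begin{itemize}
\item $H_\alpha(x_-)-k^g_\alpha$ letters of each fast species $\alpha$, and one extra letter $\beta_g$;
\item the letters $\eta(x_-+1),\dots,\eta(x_+)$;
\item one extra letter $\beta_{g-1}$, and $k^g_\alpha-H_\alpha(x_+)$ letters of each slow species $\alpha$.
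\end{itemize}
Put $F_g=F(\omega_g,t-s)$, and $F_g=0$ if $Z_g$ is empty. On the event in \eqref{chain}, $\prod_gF_g=1$ at time $t$.

Adding or removing one letter changes $J_i$ by $O(\log M)$ if both vectors have type $i$, because $\phi_+\le M$ on $W_i$. Every peak of $\omega_g$ sits at some $x\in Z_g$. Its rectangle is given by $k^g-H(x,s)$ and the two extra letters. Put
\[
E_g(x)=\exp\Big(-\sum_{\beta_{g-1}<i\le\beta_g}J_i\big(k^g-H(x,s),t-s\big)\Big).
\]
Optimize \eqref{tail} over $A$, using concavity. This gives $F_g\le M^C\sum_{x\in Z_g}E_g(x)$. It also shows that exchanging the peak at $x$ lowers $F_g$ by at most $M^CE_g(x)$.

\emph{The generator.} By the backward equation, $\partial_sF_g$ is the sum over the peaks of $\omega_g$ of the rate times the loss. A real exchange at bond $x$ acts on $F_g$ as follows.
\begin{enumerate}
\item If $Z_g\ne\emptyset$ and $x\notin Z_g$, then $\omega_g$ changes at most by a permutation of its initial fast letters or of its final slow letters. By (P1), $F_g$ is unchanged.
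\item If $x_-<x<x_+$, the same exchange occurs in $\omega_g$. Either it is the exchange of a peak at the nominal rate, or $F_g$ is unchanged.
\item If $x$ is an endpoint, it leaves $Z_g$ and $F_g$ does not increase. If $\omega_g$ has a peak at $x$, the loss is at least the nominal one. So is the rate, unless $\eta(x)$ or $\eta(x+1)$ is neutral.
\item If $Z_g$ is empty, it may become $\{x\}$. The new letters satisfy $\eta(x)<\eta(x+1)$, the first is not slow and the second is not fast. So both are neutral.
\end{enumerate}
When all the $Z_g$ are nonempty they are disjoint, so an exchange changes at most one factor. Hence $(\partial_s+\mathcal L)\prod_gF_g$ is at most $M^C$ times a sum of products $\prod_gE_g(x_g)$ with $x_g\in Z_g$, in each of which some $x=x_g$ is adjacent to a letter that is neutral for $g$. In case 4 the product is evaluated after the exchange.

Each such product determines a chain of length $d+1$ on $H(\cdot,s)$. In case 3, insert the neutral species and use the two heights on either side of that letter. In case 4, insert the smaller neutral species and use $H(x+1)$ and $H(x-1)$, which the exchange does not alter. For the other indices use $H(x_g)$. Every $k(i)-k'(i)$ then has type $i$, where $k'$ is the new chain. Therefore
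\[
(\partial_s+\mathcal L)\prod_gF_g\le M^C\sum_{k'}\mathbf 1_{\{k'\text{ lies on }H(\cdot,s)\}}\exp\Big(-\sum_iJ_i\big(k(i)-k'(i),t-s\big)\Big).
\]
The sum runs over polynomially many chains of length $d+1$, and is empty if $d=n$. Apply Dynkin's formula on $[0,t]$. The initial value of $\prod_gF_g$ satisfies the bound \eqref{chain}. So does the integral, by the induction hypothesis and the subadditivity of $J_i$.
\end{proof}

\appendix

\section{Identification of the rate function}\label{s:app}

We prove Theorem \ref{t:jv}. If $I(h)<\infty$, the monotone function $t\mapsto I_{0,t}$ has a finite derivative for a.e.\ $t$. By superadditivity, at such times
\begin{equation}\label{dens}
\frac{d}{dt}I_{0,t}\ge\sum_{x\in\R}\liminf_{\tau\downarrow0}\tau^{-1}\J(x;t-\tau,t).
\end{equation}

\subsection{Paths of finite cost are weak solutions}

At a point of differentiability put $\rho=\partial_xh$ and $e=\partial_th+\chi(\rho)$. For every $\xi$, the vector $\Delta_\xi=(\partial_th+\xi\rho,1)$ lies in $\G$, and
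\[
\phi_w(\Delta_\xi)=(\xi+u-w)\ell_w(\rho)+\phi_w(e,0).
\]
We have $\sum_\alpha e_\alpha=0$, and $e_\alpha=0$ when $\rho_\alpha=0$, by Lemma \ref{l:alg} c). If $\rho$ has $n'+1$ positive entries, $\ell_w(\rho)$ has $n'$ zeros in $(a_0,a_n)$. Each of them is a critical point of $\phi_w(\Delta_\xi)$ for some $\xi$. So $\phi_w(e,0)\ge0$ there, by Lemma \ref{l:alg} b).

The numerator of $\phi_w(e,0)$ has degree less than $n'$. If $e\ne0$, the function is therefore positive at one of these zeros. Near that zero, $\phi_w(\Delta_\xi)\ge c>0$ for all $|\xi|\le3\Lambda$. So the point contributes a positive term to \eqref{dens}. For a.e.\ $t$ there are only countably many such points, and thus $e=0$ a.e.

\subsection{Weak solutions are admissible}

Let $h$ be a weak solution and $\Delta=p(x,t)-p(y,s)$ with $s<t$. Suppose that $k_\alpha<0<k_\beta$ for some $\alpha<\beta$. Along lines of speed $\pm\Lambda$, all components of $h$ are nondecreasing in $x$. So $y$ lies in the base of the triangle with apex $(x,t)$, sides of speed $\pm\Lambda$ and base at time $s$.

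The map $(h_\alpha,h_\beta)$ sends the base, and the union of the two sides, to two nondecreasing curves with the same endpoints. The midpoint of the images of $(y,s)$ and $(x,t)$ lies above the first curve and below the second, so the degree there is $+1$. But the Jacobian is $-\rho_\alpha\rho_\beta(a_\beta-a_\alpha)\le0$. This contradiction shows that $\Delta$ has a type.

If $\Delta$ is not proper, then $\phi_w(\Delta)$ has a negative local maximum. So it takes a negative real value at some complex $w$ with $\operatorname{Im}w>0$. For this $w$ we have $\partial_x\phi_w(p)=\ell_w$ and $\partial_t\phi_w(p)=(u-w)\ell_w$, with $\operatorname{Im}\ell_w\ge c>0$. Thus $(\operatorname{Im}\phi_w(p),t)$ are bi-Lipschitz coordinates. In them
\[
\partial_t\operatorname{Re}\phi_w(p)=\operatorname{Im}w\,|\ell_w|^2/\operatorname{Im}\ell_w>0 .
\]
So $\phi_w(\Delta)$ is nonnegative whenever it is real, a contradiction.

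\subsection{Solutions of bounded variation}

Let $h$ be as in the second part of Theorem \ref{t:jv}, and put $\mu=\partial_t\mathfrak s(\rho)+\partial_x\mathfrak q(\rho)$. We use the structure theorem and the chain rule for $BV$ functions \cite[Theorems 3.78 and 3.96]{AFP}. For a.e.\ $t$, every $(x,t)$ is a point of approximate continuity of $\rho$ or a jump point as in Section \ref{s:heur}. The measure $\mu$ is carried by the jumps, with density \eqref{prod} in time. So $\mu^+$ is carried by the antishocks.

At an $i$-antishock let $A=(w_i^-,w_i^+)$. On $A$ we have $\ell_w(\rho^-)>0>\ell_w(\rho^+)$. Hence
\[
\Phi_A\big(p(x,t)-p(y,t-\tau)\big)\ge\tau\Phi_A(\dot p)-o(\tau)\qquad\text{for }|y-x|\le3\Lambda\tau .
\]
Since $J_i\ge\Phi_A$, integrating \eqref{dens} shows that $I(h)$ is at least the mass of $\mu^+$.

For the converse, fix $x$, times $s<t$, a family $i$ and a compact $K\subset W_i$. The function
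\[
G(v)=\min_{|y-x|\le3\Lambda(t-v)}\int_K\big(\phi_w(p(x,t)-p(y,v))\big)_+\,dw
\]
is Lipschitz and vanishes at $t$. Take a time $v$ as above and a minimizer $y$. We move back from $(y,v)$ along a ray of speed at most $\Lambda$ in absolute value.

At an $i$-antishock we follow the jump. The integral then increases at rate at most $J_i(\dot p)$. At any other point we follow the speed $w_i-u$ of an adjacent state. For that speed $r=w_i$ in \eqref{rep}, so $\phi\le0$ on $W_i$ and the integral increases by $o(\tau)$. At a jump, this ray lies in the left state if $w_i^-\ge r^-$, and in the right state if $w_i^+\le r^+$. By Section \ref{s:heur}, both conditions fail only at an $i$-antishock.

So $G(s)$ is at most the mass of $\mu^+$ on the $i$-antishocks in the triangle $\{|y-x|\le3\Lambda(t-v),\ s<v<t\}$. Let $K\uparrow W_i$. The limiting points $y_i$ have finite $J_i$, so they are ordered, because the profile is regular. Thus $\J(x;s,t)$ is at most the $\mu^+$-mass of the triangle. The triangles that occur in the definition of $I$ are disjoint. Hence $I(h)$ is at most the mass of $\mu^+$, and Theorem \ref{t:jv} is proved.

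\end{document}
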